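\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ot}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\mix}[1]{\lVert #1\rVert_{\mathrm{mix}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\tr}{tr}

\title{Below the Square Root for Arbitrary Matrices:\\
Faster Interior Point Methods for Smoothed\\ Linear and Quadratic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Interior point methods solve linear programs with $n$ inequalities using $\Ot(\sqrt n)$ linear system solves per bit of accuracy. We show that polynomially fewer solves suffice, for every constraint matrix, once the costs and the variable bounds carry Gaussian noise. The matrix itself is not perturbed. If the root mean square entry of the optimal primal-dual solution is at most $R$ times the noise level, our algorithm finds an exact optimum with high probability using $\Ot(n^{3/7}R^{2/7})$ solves. This improves on $\sqrt n$ whenever $R\le n^{1/4-\Omega(1)}$. The same bound holds for convex quadratic programs and monotone linear complementarity problems. For non-negative quadratic minimization with any positive semidefinite matrix of norm at most one, the bound is $\Ot(n^{3/8}R^{1/4})$. The main ingredient is a new weighted central path. Its total weight is governed by how close the optimum is to being degenerate, rather than by the dimension or the rank.
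\end{abstract}

\section{Introduction}

The iteration count of interior point methods (IPMs) has been tied to $\sqrt n$ since the work of Renegar \cite{Ren88} for linear programs, of Kojima, Mizuno and Yoshise \cite{KMY89} for monotone complementarity problems, and of Nesterov and Nemirovski \cite{NN94} for general barriers. Lee and Sidford \cite{LS19} replaced $n$ by the rank of the constraints. This gives no improvement when the number of equations and the dimension of the feasible set are both proportional to $n$.

Smaller exponents are known for special problems, such as unit capacity flows \cite{Mad13} and $\ell_p$ regression \cite{BCLL18}. Vladu \cite{Vla25} obtained $\Ot(n^{1/3})$ iterations for scaling and for non-negative quadratic minimization with symmetric M-matrices. Liu, Sidford and Tu \cite{LST26} then reduced the count for scaling to polylogarithmic. Both analyses depend on the sign pattern of the matrix. Vladu asks whether more general matrices, and linear programs in particular, admit fewer than $\sqrt n$ iterations. On the negative side, there are polynomial lower bounds for standard families of IPMs \cite{TY96,MT14}.

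Smoothed analysis is a natural way around such examples, but it has not so far changed the exponent. Dunagan, Spielman and Teng \cite{DST11,ST03} perturb the entire input and replace the bit length by a logarithm. The factor $\sqrt n$ remains. Mizuno, Todd and Ye \cite{MTY93} anticipate smaller iteration counts, but their argument is heuristic, since it assumes that the iterates behave randomly.

In this work we break the $\sqrt n$ bound in a smoothed model which leaves the matrix untouched, and so preserves sparsity and graph structure. Perturbations of costs and bounds are also the ones that simplex codes apply, and they were recently used to analyze the simplex method \cite{BBHK25}. We consider two problems. Here $z^+$ and $z^-$ denote the positive and negative parts of a vector $z=z^+-z^-$.

\paragraph{Monotone Linear Complementarity (\texttt{LCP}).}
\begin{itemize}
\item \textbf{Input:} A vector $q\in\R^n$ and a matrix $E=[E_x\ E_s]\in\R^{n\times 2n}$ which is \emph{monotone}: $E_xx+E_ss=0$ implies $\ip xs\ge0$.
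\item \textbf{Output:} Vectors $x,s\ge0$ with $E_xx+E_ss=q$ and $\ip xs=0$. We encode them as $z=x-s$, so that $(x,s)=(z^+,z^-)$.
\end{itemize}

\paragraph{Quadratic Optimization (\texttt{QO}).}
\begin{itemize}
\item \textbf{Input:} A positive semidefinite matrix $A\in\R^{n\times n}$ and a vector $b\in\R^n$.
\item \textbf{Output:} A minimizer of $\frac12x^\top Ax-b^\top x$ over $x\ge0$.
\end{itemize}

\texttt{LCP} contains linear and convex quadratic programming. \texttt{QO} is the problem of \cite{Vla25} without the M-matrix assumption.

\subsection{Our Results}

We count \emph{linear solves}. A solve is one linear system, with a single right-hand side, whose matrix is $E_xD-E_sD'$ or $EDE^\top$ for non-negative diagonal $D,D'$. For a linear program with constraint matrix $A$, these reduce to the usual normal equations in $ADA^\top$. The remaining work per solve is $\Ot(n)$ scalar operations and $O(1)$ matrix-vector products. We assume exact real arithmetic. The notation $\Ot$ hides factors polylogarithmic in $nR$ and nothing else.

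\begin{thm}\label{thm:main}
Let $E$ be monotone with $\nm E\le1$, let $\bar q\in\R^n$ be arbitrary, and let $q\sim N(\bar q,\sigma^2I)$. There is a randomized algorithm which, given $E,q,\sigma$ and $R\ge1$, has the following guarantee with probability $1-O(1/n)$. If \texttt{LCP}$(E,q)$ has a solution with $\nm{z^*}_2\le R\sigma\sqrt n$, then the algorithm returns an exact solution after
\[
\Ot\big(n^{3/7}R^{2/7}\big)
\]
linear solves.
\end{thm}

The condition $\nm E\le1$ only fixes the scale of the noise. It places no restriction on the matrices of a linear or quadratic program.

\begin{cor}\label{cor:lp}
Let $A$ be any matrix with $n$ columns, let $b$ be in its range, and let $H\succeq0$, possibly $H=0$. Consider
\[
\min\ c^\top x+\tfrac12x^\top Hx\quad\text{subject to}\quad Ax=b,\ \ x\ge\ell\,,
\]
where $c\sim N(\bar c,\sigma^2I)$ and $\ell\sim N(\bar\ell,\sigma^2I)$ are independent. With probability $1-O(1/n)$ the following holds. If there is an optimum $x^*$ whose bound multipliers $s^*$ satisfy $\nm{x^*-\ell}_2^2+\nm{s^*}_2^2\le R^2\sigma^2n$, then an exact optimum is found after $\Ot(n^{3/7}R^{2/7})$ linear solves.
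\end{cor}

\begin{thm}\label{thm:qo}
Let $0\preceq A\preceq I$, $b\sim N(\bar b,\sigma^2I)$ and $R\ge1$. With probability $1-O(1/n)$ the following holds. If \texttt{QO}$(A,b)$ has a minimizer with $\nm{x^*}_2^2+\nm{Ax^*-b}_2^2\le R^2\sigma^2n$, then an exact minimizer is found after $\Ot(n^{3/8}R^{1/4})$ linear solves.
\end{thm}

For problems over a box, no assumption on the solution is needed. The next statement covers convex quadratic minimization ($M$ symmetric) and bilinear saddle point problems ($M$ skew-symmetric).

\begin{cor}\label{cor:box}
Let $M+M^\top\succeq0$, $\nm M\le1$, $\bar c\in[-1,1]^n$ and $\sigma\le(16\log n)^{-1/2}$. Let $c\sim N(\bar c,\sigma^2I)$ and $u\sim N(1,\sigma^2I)$ be independent. With probability $1-O(1/n)$, one finds $x\in[0,u]$ such that $\ip{Mx+c}{x'-x}\ge0$ for all $x'\in[0,u]$, using $\Ot(n^{3/7}\sigma^{-2/7})$ linear solves. Here $\Ot$ hides powers of $\log(n/\sigma)$.
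\end{cor}

To our knowledge, these are the first bounds of the form $n^{1/2-\Omega(1)}$ for solving linear programs with arbitrary constraint matrices to high accuracy. They are smoothed bounds, and they do not settle the worst-case question of \cite{Vla25}. They follow from an instance-wise bound which involves no noise (Theorem~\ref{thm:instance}). The algorithm is outlined below, and its stages are specified in Section~\ref{sec:count}.

\begin{algorithm}[H]
\caption{Complementarity IPM.}\label{alg:main}
\begin{algorithmic}[1]
\Require Monotone $E$, vector $q$, threshold $t>0$, regularization $\lambda_0\in(0,1)$.
\State \textbf{Stage 0.} Find the solution $z^0$ of a $\lambda_0$-regularized problem by a fixed point iteration.
\State Let $B=\{i:z^0_i>0\}$. \Comment{A guess for the optimal partition.}
\State \textbf{Stage 1.} Compute barrier weights at $z^0$.
\State \textbf{Stage 2.} Keep $\lambda=\lambda_0$, and follow the weighted path as $\mu$ increases to $t^2$.
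\State \textbf{Stage 3.} Follow the weighted path as $\mu$ and $\lambda$ decrease in proportion.
\State After each step of Stage 3, test the indicated basis, and return it if it is optimal.
\end{algorithmic}
\end{algorithm}

\subsection{Notation, Terminology, and Overview of the Method}

Suppose $\sigma=1$ and $R=O(1)$. A fixed point iteration solves the problem with Tikhonov regularization $\lambda_0$ in $\Ot(1/\lambda_0)$ steps. The signs of this solution predict which of $x_i,s_i$ is positive at the optimum. Among coordinates of magnitude above $t$, only $O(n\lambda_0/t^2)$ predictions are wrong. Because of the noise, only $O(nt)$ coordinates have magnitude below $t$. With $\lambda_0=t^3$, all but $k=O(nt)$ predictions are therefore correct. If we could finish in $\Ot(\sqrt k)$ iterations, the total would be $t^{-3}+\sqrt{nt}$, which is $n^{3/7}$ at $t=n^{-1/7}$.

The difficulty is that we do not know which predictions are wrong, so no constraint can be dropped. A weighted path $x_is_i=\mu w_i$ can be followed at speed $(\sum_iw_i)^{-1/2}$, provided that no variable can reach zero within a short step. The weights of Lee and Sidford achieve this, but they sum to the rank, because every tight constraint has leverage close to one.

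We use the prediction to treat both sides symmetrically. Call $\zeta_i$ the member of $\{x_i,s_i\}$ predicted to be positive, and $\xi_i$ the other one. We protect $\zeta_i$ by a Lewis-type weight. This weight is computed with a ridge term which accounts for the fact that the variables $\xi$ can hardly move. As a result, a constraint which is safely tight receives as little weight as one which is safely slack. Three facts make this work.
\begin{enumerate}
\item The weights are the gradient of a convex-concave log-determinant. Their Jacobian is therefore monotone, and damped Newton steps can track them (Section~\ref{sec:step}).
\item Along the whole path, the total weight is bounded by the number of wrong predictions and by the degeneracy of two fixed points, $z^0$ and $z^*$ (Section~\ref{sec:weight}). Thus we never need the iterates to be random.
\item The degeneracy of these two points is controlled by a ratio of Jacobian determinants. A single Gaussian change of variables bounds this ratio by $e^{O(nt)}$, for every matrix (Section~\ref{sec:smooth}).
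\end{enumerate}

Several tools are borrowed. Log-determinant barriers go back to Vaidya \cite{Vai96}. Lewis weight barriers, the mixed norm, and the tracking of noisy weights by a soft maximum are due to Lee and Sidford \cite{LS19}; see also \cite{CLS21,BLSS20}. Ridge leverage scores appear in \cite{AM15}. Stage 0 is the Peaceman--Rachford iteration \cite{LM79}. Increasing $\mu$ before decreasing it follows \cite{Vla25}, and the final rounding follows \cite{Ye92}. Starting an IPM from a first-order solution has been studied experimentally by Rothberg \cite{Rot26}.

\section{Preliminaries}

Operations on vectors are pointwise, and an unmarked norm is Euclidean. We assume that $n$ exceeds a large constant, since otherwise we can try all sign patterns.

\subsection{Monotone systems}

Let $L=\ker E$. The map $(x,s)\mapsto x+s$ is injective on $L$, so $\dim L=n$ and the map is a bijection onto $\R^n$. We call $(x,s)$ \emph{feasible} if $E_xx+E_ss=q$, with no sign constraints.

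Given $B\subseteq[n]$, we write $(\zeta_i,\xi_i)=(x_i,s_i)$ for $i\in B$ and $(\zeta_i,\xi_i)=(s_i,x_i)$ for $i\notin B$. The equation becomes $E_\zeta\zeta+E_\xi\xi=q$. Any two feasible pairs satisfy
\begin{equation}\label{eq:mono}
\ip{\zeta-\zeta'}{\xi-\xi'}\ge0\,.
\end{equation}
For a vector $z$ without zero entries, let $B(z)=\{i:z_i>0\}$.

\begin{fact}\label{fact:det}
There are numbers $\Delta_{B,I}\ge0$ such that for all vectors $d,d'\ge0$,
\[
J_B(d,d'):=\big|\det\big(E_\zeta\diag d-E_\xi\diag d'\big)\big|=\sum_{I\subseteq[n]}\Delta_{B,I}\prod_{i\notin I}d_i\prod_{i\in I}d'_i\,.
\]
Moreover $J_B(d,d')>0$ when $d,d'>0$.
\end{fact}
\begin{proof}
For $d,d'>0$, a kernel vector $y$ gives $(dy,-d'y)\in L$, and monotonicity forces $y=0$. So the determinant has constant sign on positive vectors. It is multilinear in the columns, and each coefficient is its value at a pair of complementary indicator vectors. By continuity, all nonzero coefficients have the same sign.
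\end{proof}

For $\lambda\in[0,1)$ define
\[
\Psi_\lambda(z)=E_x(z^+-\lambda z^-)+E_s(z^--\lambda z^+)\,.
\]
The solutions of \texttt{LCP} are the preimages of $q$ under $\Psi_0$. In the coordinates given by $B(z)$, the equation $\Psi_\lambda(z)=q$ says that $(|z|,-\lambda|z|)$ is feasible.

\begin{lem}[regularized solution]\label{lem:reg}
For $\lambda_0\in(0,1)$, the equation $\Psi_{\lambda_0}(z)=q$ has a unique solution $z^0$. It can be approximated to distance $\varepsilon$ with $O(\lambda_0^{-1}\log(2+\nm{z^0}/\varepsilon))$ solves. If $z^0$ has no zero entries and $z^*$ solves \texttt{LCP}, then
\[
\nm{z^0}\le\nm{z^*}\qquad\text{and}\qquad\sum_{i:\,z^0_iz^*_i<0}|z^0_iz^*_i|\le\lambda_0\nm{z^*}^2/4\,.
\]
\end{lem}
\begin{proof}
Let $S(y)=x-s$, where $(x,s)$ is the unique feasible pair with $x+s=y$. Evaluating $S$ takes one solve, and $S$ is $1$-Lipschitz by \eqref{eq:mono}. The equation $\Psi_{\lambda_0}(z)=q$ is equivalent to $z=S((1-\lambda_0)|z|)/(1+\lambda_0)$. The right side is a contraction with factor $\frac{1-\lambda_0}{1+\lambda_0}$, and we iterate it from zero.

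Now use the coordinates given by $B(z^0)$. Let $\zeta^0=|z^0|$, and let $(\zeta^*,\xi^*)\ge0$ represent $z^*$. By \eqref{eq:mono},
\[
\ip{\zeta^0}{\xi^*}+\lambda_0\nm{\zeta^0}^2\le\lambda_0\ip{\zeta^0}{\zeta^*}\le\lambda_0\nm{\zeta^0}\nm{z^*}\,.
\]
Both claims follow.
\end{proof}

\subsection{Leverage scores}

Fix $B$ and positive vectors $a=e^\theta$, $a'=e^{\theta'}$. Let $P$ be the orthogonal projector of $\R^{2n}$ onto
\[
\big\{(\sqrt a\,\zeta,\ \xi/\sqrt{a'}):(\zeta,\xi)\in L\big\}\,.
\]
Define $\pi_i=P_{ii}$ and $\pi'_i=1-P_{n+i,n+i}$, and let $\Pi=(\pi,\pi')$. Since $\tr P=n$, the two vectors have the same sum, which we call
\[
\mass_B(a,a')=\sum_i\pi_i=\sum_i\pi'_i\,.
\]

\begin{lem}\label{lem:lev}
Let $\mathcal C$ be the Jacobian of $\Pi$ with respect to $(\theta,\theta')$.
\begin{enumerate}
\item Every $(\zeta,\xi)\in L$ satisfies $a_i\zeta_i^2\le\pi_i\big(\ip a{\zeta^2}+\ip{1/a'}{\xi^2}\big)$.
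\item $\mathcal C$ is symmetric, $0\preceq\mathcal C\preceq2\diag\Pi$, and $|(\mathcal Cy)_j|\le2\Pi_j\nm y_\infty$. Its upper left $n\times n$ block has entries $\pi_i1_{i=j}-P_{ij}^2$, and is at most $\diag\pi$ in the semidefinite order.
\item The mass is nondecreasing in every entry of $a$ and $a'$. Multiplying both vectors by $\rho\ge1$ multiplies it by at most $\rho^2$. Changing $a_i$, $a_i'$ and the membership of $i$ in $B$, for a single $i$, changes it by at most $3$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim is Cauchy--Schwarz applied to the $i$-th column of $P$.

The derivative of $P_{jj}$ with respect to the logarithm of the weight of coordinate $l$ is $P_{jj}1_{j=l}-P_{jl}^2$. Hence $\mathcal C_{jl}=\epsilon_j\epsilon_l(P_{jj}1_{j=l}-P_{jl}^2)$, where $\epsilon$ is $+1$ on the first $n$ coordinates and $-1$ on the rest. Since $P^2=P$, we have $\sum_{l\ne j}|\mathcal C_{jl}|=\mathcal C_{jj}=P_{jj}(1-P_{jj})\le\Pi_j$. This diagonal dominance, together with the Schur product theorem for the upper left block, gives the second claim.

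For the third, $\partial\mass/\partial\theta_i=\sum_{j>n}P_{ij}^2$ lies in $[0,\mathcal C_{ii}]$, and $\mathcal C_{ii}=\partial\pi_i/\partial\theta_i\le\pi_i$. The same holds for $\theta'_i$ and $\pi'_i$. This gives monotonicity and the factor $\rho^2$. It also shows that changing one entry changes the mass by at most $1$, because $\pi_i,\pi_i'\in[0,1]$. Finally, switching the membership of $i$ while replacing $(a_i,a_i')$ by $(1/a_i',1/a_i)$ only permutes two coordinates of $P$. This changes the mass by at most $1$.
\end{proof}

All entries of $\Pi$ are squared column norms of $P$ or $I-P$. By Johnson--Lindenstrauss sketching \cite{SS11}, they can all be estimated within a factor $1\pm\eta$, with failure probability $\rho$, using $O(\eta^{-2}\log(n/\rho))$ solves.

\section{An IPM That Adapts to Degeneracy}

Fix $t>0$ and $\lambda_0\in(0,1)$, and let $\varphi(z)=\lambda_0+t^2/(t+|z|)^2$, applied pointwise.

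\begin{defn}[degeneracy]
For a vector $z$ without zero entries, let
\[
\deg(z)=\#\{i:|z_i|\le t\}+\mass_{B(z)}\big(\varphi(z),\varphi(z)\big)\,.
\]
\end{defn}

The first term counts small coordinates. The second is an effective rank of the simplex tableau at $z$, with rows and columns scaled by $\sqrt{\varphi(z)}$. We always have $\deg(z)\le2n$.

\begin{thm}\label{thm:instance}
Let $E$ be monotone and let $q$ be arbitrary. Let $z^*$ be a solution of \texttt{LCP}$(E,q)$, and let $z^0=\Psi_{\lambda_0}^{-1}(q)$. Suppose that all entries of $z^*$ and $z^0$ have magnitude at least $\varepsilon>0$, and that $J_{B(z^*)}(1,0)>0$. Put
\[
k=1+\deg(z^*)+\deg(z^0)+\lambda_0\nm{z^*}^2/t^2\,.
\]
With probability $1-O(1/n)$, Algorithm~\ref{alg:main} returns an exact solution. Stage 0 uses $1/\lambda_0$ solves and the other stages use $\sqrt k$ solves, both up to factors polylogarithmic in $n+k+1/\lambda_0+t/\varepsilon$.
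\end{thm}

\subsection{Setting up the IPM}

Throughout, $B=B(z^0)$. Let $C$ be a sufficiently large absolute constant. Constants inside $O(\cdot)$ do not depend on $C$. We use the parameters
\[
\alpha=\frac1{\log n},\quad p=\frac C\alpha,\quad\kappa=\frac\alpha{4p},\quad Q=\frac{Cp}\kappa,\quad c=\frac\kappa C,\quad\Lambda=\frac{5\log n}c,\quad h=\frac\kappa{20\Lambda}\,.
\]
All of them, and their inverses, are polylogarithmic in $n$. We set $\beta=1-\alpha$, except during Stage 1.

Given positive vectors $\zeta$ and $v$, let $\pi,\pi'$ be the leverage scores for
\[
a=v^\beta\,\frac{t^2}{\zeta^2}\,,\qquad a'=\frac{t^2}{\zeta^2}+\lambda_0\,,
\]
and define
\[
\chi=\frac{t^2}{t^2+\lambda_0\zeta^2}\,,\qquad g=\pi+\frac1n\,,\qquad\omega=g+\chi\pi'\,.
\]
The condition $v=g$ is a Lewis weight equation, and $\omega$ is the target weight of the path.

\begin{defn}[centered state]
A \emph{state} consists of positive vectors $\zeta,\xi,v$ and scalars $\mu\in(0,t^2]$, $\lambda\in(0,\lambda_0]$ such that $(\zeta,\ \xi-\lambda\zeta)$ is feasible. Its weights and its error are
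\[
w=\frac{\xi\zeta}\mu\,,\qquad W=\sum_iw_i\,,\qquad e=\Big(\log\frac w\omega\,,\ \log\frac vg\Big)\in\R^{2n}\,.
\]
The state is \emph{centered} if $\nm e_\infty\le c$.
\end{defn}

In a centered state we have $\frac1{2n}\le v\le2$ and $\frac1{2n}\le w\le3$. By the choice of $\alpha$, the vectors $v^\beta$, $v$ and $g$ agree up to constant factors, and all three are $O(w)$. For $u,y\in\R^n$ and $\delta\in\R^{2n}$ we write
\[
\nm{(u,y)}_{w,v}^2=2\ip w{u^2}+\beta\ip v{y^2}\,,\qquad\mix\delta=\max\big\{\nm\delta_\infty,\ Q\nm\delta_{w,v}\big\}\,.
\]

The following lemma describes how the weights react to a move. It is proved in Appendix~\ref{app}.

\begin{lem}[Jacobian of the weights]\label{lem:jac}
Let $K$ be the Jacobian of the map $(\log\zeta,\log v)\mapsto(\log(\zeta/\omega),\log(v/g))$ at any point, and let $m=(u,y)$.
\begin{enumerate}
\item If $\beta=1-\alpha$, then $\nm{(K-pI)m}_{\omega,g}\le(1-2\kappa)\,p\,\nm m_{\omega,g}$.
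\item If $\beta\in[0,1-\alpha]$, then $\nm{Km}_\infty=O(\nm m_\infty)$, and
\[
\big|(Km)_{n+i}-py_i\big|\le(1-4\kappa)\,p\,|y_i|+\ip g{y^2}^{1/2}+4\nm u_\infty\,.
\]
\item If $\beta\in[0,1-\alpha]$, the lower right block of $K$ is self-adjoint for the inner product with weights $g$, and its spectrum lies in $[\alpha,1]$.
\end{enumerate}
\end{lem}

\subsection{Following the central path}\label{sec:step}

A step takes a vector $\delta=(\delta_1,\delta_2)$ and new parameters $\mu^+,\lambda^+$, and sets
\begin{equation}\label{eq:step}
\zeta^+=\zeta(1+u)\,,\qquad\xi^+=\xi(1+r)\,,\qquad v^+=v\,e^{y}\,.
\end{equation}
Here $y=\delta_2/p$, and $(u,r)$ is determined by the conditions that $r+pu=\delta_1$ and that $(\zeta^+,\xi^+-\lambda^+\zeta^+)$ is feasible. This is one linear solve, and it is nonsingular by Fact~\ref{fact:det}.

We allow two kinds of steps.
\begin{itemize}
\item An \emph{upward} step has $\lambda^+=\lambda$ and $\mu^+=\min\{e^\gamma\mu,t^2\}$. For such a step let $V=0$.
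\item A \emph{downward} step has $(\mu^+,\lambda^+)=e^{-\gamma}(\mu,\lambda)$. For such a step let $V=\lambda\nm\zeta^2/\mu$.
\end{itemize}
In both cases the step size is
\begin{equation}\label{eq:gamma}
\gamma=\frac{\kappa h}{CQ\log n\,\sqrt{p\,(1+W+V)}}\,.
\end{equation}

\begin{lem}[step lemma]\label{lem:step}
If the state is centered and $\mix\delta\le h$, then the step produces a state whose error $e^+$ satisfies $\mix{e^+-e-\delta}\le(1-\kappa)h$. The norm is taken at the old state.
\end{lem}
\begin{proof}
\emph{Energy of the step.} The difference of the two feasible pairs is
\[
(\zeta u,\ \Delta\xi)\in L\,,\qquad\text{where}\quad\Delta\xi=\xi r-\lambda^+\zeta u+(\lambda-\lambda^+)\zeta\,.
\]
Let $\nu=\lambda^+\zeta^2/\mu$, $\eta=(\lambda-\lambda^+)/\lambda^+$ and $d^2=\eta^2\sum_i\nu_i\le4\gamma^2V$. Monotonicity gives
\[
\ip w{ur}\ge\ip\nu{u^2}-\eta\ip\nu u\ge\tfrac12\ip\nu{u^2}-\tfrac12d^2\,.
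\]
Put $m=(u,y)$, so that $\delta=(r,0)+pm$. Expanding the square and using \eqref{eq:gamma}, we get
\begin{equation}\label{eq:energy}
2\ip w{r^2}+2p\ip\nu{u^2}+p^2\nm m_{w,v}^2\le\nm\delta_{w,v}^2+2pd^2\le(1+c)\,\frac{h^2}{Q^2}\,.
\end{equation}

\emph{No variable moves far.} Apply Lemma~\ref{lem:lev}(1) to $(\zeta u,\Delta\xi)$. The left side is $t^2v_i^\beta u_i^2$, and $\pi_i=O(v_i^\beta)$. The first term on the right is $t^2\ip{v^\beta}{u^2}=O(t^2\ip w{u^2})$. For the second term we bound the three parts of $\Delta\xi$ separately. We use $a'\ge t^2/\zeta^2$ for the first and $a'\ge\lambda_0\ge\lambda^+$ for the others. Since $\mu\le t^2$ and $w\le3$,
\[
\sum_j\frac{\xi_j^2r_j^2}{a'_j}\le3t^2\ip w{r^2}\,,\quad
\sum_j\frac{(\lambda^+\zeta_ju_j)^2}{a'_j}\le t^2\ip\nu{u^2}\,,\quad
\sum_j\frac{(\lambda-\lambda^+)^2\zeta_j^2}{a'_j}\le t^2d^2\,.
\]
Together with \eqref{eq:energy}, this gives $\nm u_\infty=O(h/Q)$. Hence $\nm r_\infty\le h+p\nm u_\infty\le2h$, and the new vectors are positive.

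\emph{Change in the error.} Let $\widetilde m=(\log(1+u),y)$. Let $K_\tau$ be the Jacobian of Lemma~\ref{lem:jac} at the point $(\log\zeta,\log v)+\tau\widetilde m$. Then
\[
e^+-e-\delta=\int_0^1(K_\tau-pI)\widetilde m\,d\tau+\Big(\log(1+r)-r+p\big(\log(1+u)-u\big)-\log\frac{\mu^+}\mu\,,\ 0\Big).
\]
By \eqref{eq:energy} and the bounds on $u$ and $r$, the second-order terms have mixed norm $O(h^2)$. By \eqref{eq:gamma}, the term $\log(\mu^+/\mu)$ has mixed norm $O(\kappa h/C)$. Since $h\le\kappa/C$, their total is at most $\kappa h/2$. It remains to bound the mixed norm of $(K_\tau-pI)\widetilde m$ by $(1-\frac32\kappa)h$.

By Lemma~\ref{lem:jac}(2), along the segment the vectors $(\omega,g)$ stay within a factor $e^{c+O(h)}$ of $(w,v)$. Lemma~\ref{lem:jac}(1) and \eqref{eq:energy} then give
\[
Q\nm{(K_\tau-pI)\widetilde m}_{w,v}\le e^{O(c)}(1-2\kappa)h\le(1-\tfrac32\kappa)h\,.
\]
For the $\ell_\infty$ norm we use Lemma~\ref{lem:jac}(2). The first $n$ entries are $O(p\nm u_\infty+\nm y_\infty)=O(ph/Q+h/p)$, which is at most $h/2$. The last $n$ entries are at most $(1-4\kappa)h+O(h/Q)\le(1-3\kappa)h$.
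\end{proof}

We cannot evaluate $e$ exactly with few solves, but sketching gives an estimate $\bar e$ with $\nm{\bar e-e}_\infty\le h$. We choose
\begin{equation}\label{eq:delta}
\delta\in\arg\min\big\{\ip{\sinh(\Lambda\bar e)}{\delta'}:\mix{\delta'}\le h\big\}\,.
\end{equation}
The minimizer is a clipped multiple of $-\sinh(\Lambda\bar e)/(2w,\beta v)$, and can be found by sorting. The next lemma is a version of the chasing game of \cite{LS19}. We include its proof in Appendix~\ref{app}.

\begin{lem}[tracking lemma]\label{lem:track}
Let $\Phi(e)=\sum_j\cosh(\Lambda e_j)$, where $e$ has at most $2n$ entries. Let $\mix\cdot$ be any norm which depends only on the absolute values of the entries, dominates $\ell_\infty$, and is at most $n$ on coordinate vectors. If $\nm{\bar e-e}_\infty\le h$, $\delta$ is given by \eqref{eq:delta}, and $\mix{e^+-e-\delta}\le(1-\kappa)h$, then $\Phi(e^+)\le\max\{\Phi(e),16n^3\}$.
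\end{lem}

The inequality $\Phi(e)\le n^4$ implies $\nm e_\infty\le c$. By Lemmas~\ref{lem:step} and~\ref{lem:track}, once this inequality holds, all later states are centered.

\subsection{Bounding the total weight}\label{sec:weight}

By \eqref{eq:gamma}, the speed of the method is determined by $W$. We bound it by comparing the current state with a fixed vector $z$.

\begin{lem}[weight lemma]\label{lem:weight}
Consider a centered state and a vector $z$ without zero entries. Let $X$ consist of the indices with $|z_i|\le t$ and the indices on which $B(z)$ and $B$ disagree. Suppose that $G\ge0$ and
\[
\sum_{i\notin X}w_i\frac{|z_i|}{\zeta_i}\le W+G\,.
\]
Then $W=O\big(1+G+(\deg(z)+|X|)\,\mathcal L\big)$, where $\mathcal L=\log(n/\lambda_0+\nm\zeta_\infty^2/t^2)$.
\end{lem}
\begin{proof}
Let $\Theta=(\theta,\theta')=(\log a,\log a')$. Define $\bar\Theta=(\bar\theta,\bar\theta')$ to agree with $\Theta$ on the indices in $X$, and set
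\[
\bar\theta_i=\bar\theta'_i=12+\log(\lambda_0+t^2/z_i^2)\qquad\text{for }i\notin X\,.
\]
Let $\bar\Pi$ be the leverage scores at $\bar\Theta$. Since $\mathcal C\succeq0$ everywhere,
\begin{equation}\label{eq:compare}
\ip\Pi{\bar\Theta-\Theta}\le\ip{\bar\Pi}{\bar\Theta-\Theta}\,.
\end{equation}

We first bound the left side from below. Fix $i\notin X$ and let $\varrho_i=|z_i|/\zeta_i$. Since $v_i\le2$, we have $\bar\theta_i-\theta_i\ge11-2\log\varrho_i\ge11-2\varrho_i$. The function $u\mapsto\log(\lambda_0+t^2e^{-2u})$ is convex, with derivative $-2\chi_i$ at $u=\log\zeta_i$. Hence $\bar\theta_i'-\theta_i'\ge11-2\chi_i\varrho_i$. Now use $\pi+\chi\pi'\le\omega\le2w$ and $W\le2\sum_i\omega_i\le4\mass_B(a,a')+2$. These give
\[
\ip\Pi{\bar\Theta-\Theta}\ge22\big(\mass_B(a,a')-|X|\big)-4(W+G)\ge W-11-22|X|-4G\,.
\]

For the right side, note that $\bar\theta_i=\bar\theta_i'\le13$ off $X$. Also $\theta_i\ge-\log(2n\zeta_i^2/t^2)$ and $\theta_i'\ge\log\lambda_0$. So every entry of $\bar\Theta-\Theta$ is at most $O(\mathcal L)$. Off $X$ we have $e^{\bar\theta_i}=e^{\bar\theta_i'}\le4e^{12}\varphi(z_i)$, and $B$ agrees with $B(z)$. Lemma~\ref{lem:lev}(3) therefore gives $\nm{\bar\Pi}_1=O(\deg(z)+|X|)$. Substituting both bounds into \eqref{eq:compare} completes the proof.
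\end{proof}

\subsection{Counting the iterations}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
We let the $j$-th leverage score estimate fail with probability $(nj)^{-2}$, and condition on no failure. Let $G=\lambda_0\nm{z^*}^2/t^2\le k$.

\emph{Stage 0.} Run the iteration of Lemma~\ref{lem:reg}. After each iteration, take the current sign pattern, solve $(E_\zeta-\lambda_0E_\xi)\zeta=q$, and stop if $\zeta>0$. By uniqueness, this recovers $z^0$ exactly. It happens at the latest when the error drops below $\varepsilon$. Since $\nm{z^0}\le\nm{z^*}\le t\sqrt{k/\lambda_0}$, the cost is as claimed. Let $\zeta^0=|z^0|$.

\emph{Stage 1.} We keep $\zeta=\zeta^0$ and track only $e=\log(v/g)$, in the norm $\max\{\nm\delta_\infty,Q\ip v{\delta^2}^{1/2}\}$. We start at $\beta=0$, where $g$ does not depend on $v$, and let $v$ be an estimate of $g$. Each step chooses $\delta$ by \eqref{eq:delta}, multiplies $v$ by $e^{\delta/p}$, and increases $\beta$ by $\gamma$, until $\beta=1-\alpha$. Here $\gamma$ is given by \eqref{eq:gamma} with $W=\sum_iv_i$ and $V=0$.

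Suppose $\nm e_\infty\le c$. By Lemma~\ref{lem:jac}(2,3), the update of $v$ changes $e$ by $\delta$ plus a vector of norm at most $(1-2\kappa)h$. The update of $\beta$ changes $\theta$ by $O(\gamma\log n)$ in $\ell_\infty$. By Lemma~\ref{lem:lev}(2), it changes $e$ by a vector of norm $O(\kappa h/C)$. So Lemma~\ref{lem:track} applies, and $\Phi\le16n^3$ throughout.

We have $a\le2a'$, and $a'_i\le4\varphi(z_i^0)$ whenever $|z^0_i|>t$. By Lemma~\ref{lem:lev}(3), $\sum_iv_i=O(1+\deg(z^0))$. The stage therefore takes $\sqrt k$ steps, up to polylogarithmic factors.

\emph{Stage 2.} Set $\lambda=\lambda_0$ and $\mu=\min\{t^2,\lambda_0\min_i(\zeta^0_i)^2/n^2\}$. Set $\xi=\mu\bar\omega/\zeta^0$, where $\bar\omega$ is an estimate of $\omega$. Solve for the vector $\zeta$ which makes $(\zeta,\xi-\lambda_0\zeta)$ feasible. Comparing with the feasible pair $(\zeta^0,-\lambda_0\zeta^0)$, inequality \eqref{eq:mono} gives
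\begin{equation}\label{eq:up}
\lambda_0\nm{\zeta-\zeta^0}^2\le\ip\xi{\zeta-\zeta^0}\,.
\end{equation}
Thus $\nm{\zeta-\zeta^0}\le\nm\xi/\lambda_0$, and $\zeta=(1\pm O(n^{-3/2}))\zeta^0$. By Lemma~\ref{lem:jac}(2), we have obtained a state with $\Phi(e)\le n^4$.

We now take upward steps until $\mu=t^2$. Every state in this stage satisfies \eqref{eq:up}, which can be rewritten as
\[
\sum_iw_i\frac{\zeta_i^0}{\zeta_i}+\frac{\lambda_0}\mu\nm{\zeta-\zeta^0}^2\le W\,.
\]
Since $W\le3n$, this gives $\nm\zeta^2/t^2=O((n+k)/\lambda_0)$. It also allows us to apply Lemma~\ref{lem:weight} with $z=z^0$, for which $|X|\le\deg(z^0)$. We obtain $W=O(k\log((n+k)/\lambda_0))$. The total increase of $\log\mu$ is logarithmic in $n+1/\lambda_0+t/\varepsilon$, so the number of steps is as claimed.

\emph{Stage 3.} We take downward steps, so $\lambda/\mu=\lambda_0/t^2$ throughout. Let $(\zeta^*,\xi^*)\ge0$ represent $z^*$ in the coordinates given by $B$. By \eqref{eq:mono} and $\ip{\zeta^*}{\xi^*}=0$,
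\[
\ip\xi{\zeta^*}+\ip\zeta{\xi^*}+\lambda\nm\zeta^2\le\mu W+\lambda\ip\zeta{\zeta^*}\,.
\]
Using $\ip\zeta{\zeta^*}\le\frac12\nm\zeta^2+\frac12\nm{z^*}^2$, we get
\begin{equation}\label{eq:down}
\frac{\ip\xi{\zeta^*}+\ip\zeta{\xi^*}}\mu+\frac V2\le W+\frac G2\,.
\end{equation}
In particular $V\le2W+G$, and $\nm\zeta^2/t^2=V/\lambda_0=O((n+k)/\lambda_0)$.

We apply Lemma~\ref{lem:weight} with $z=z^*$. Off $X$ we have $\zeta_i^*=|z_i^*|$, so its hypothesis follows from \eqref{eq:down}. By Lemma~\ref{lem:reg}, at most $G/4$ indices have $z_i^0z_i^*<0$ with both magnitudes above $t$. Hence $|X|\le\deg(z^*)+\deg(z^0)+G/4\le k$. We conclude that $W+V=O(k\log((n+k)/\lambda_0))$. Halving $\mu$ therefore takes $\sqrt k$ steps, up to polylogarithmic factors.

After each step we switch the membership of every $i$ with $\xi_i>\zeta_i$ in a copy of $B$. For the resulting partition we try to solve $E_\zeta\zeta=q$, and we stop if the solution is non-negative. Let $N=3n+G$, and suppose $\mu<\varepsilon^2/(2nN^2)$. If $\zeta^*_i\ge\varepsilon$, then \eqref{eq:down} gives $\xi_i\le\mu N/\varepsilon$. It follows that $\zeta_i=\mu w_i/\xi_i\ge\varepsilon/(2nN)>\xi_i$. In the same way, $\xi_i^*\ge\varepsilon$ implies $\xi_i>\zeta_i$. The tested partition is then $B(z^*)$. Its system is nonsingular by assumption, so we recover $z^*$. This happens after logarithmically many halvings of $\mu$.
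\end{proof}

\section{Smoothed Analysis}\label{sec:smooth}

By scaling, we may assume $\sigma=1$. We first relate the mass to a determinant.

\begin{lem}\label{lem:massdet}
For every $B$ and every vector $d>0$,
\[
\mass_B(d,d)\le2\log\frac{J_B(1,3d)}{J_B(1,d)}\,.
\]
\end{lem}
\begin{proof}
Let $D=\diag d$. The subspace $\{(D^{1/2}\zeta,D^{-1/2}\xi):(\zeta,\xi)\in L\}$ is monotone. It can be written as $\{(Ty,(I-T)y):y\in\R^n\}$, where
\[
T=-D^{1/2}(E_\zeta-E_\xi D)^{-1}E_\xi D^{1/2}\,.
\]
Monotonicity says that $\nm{Ty}^2\le\ip y{Ty}$ for all $y$, so $\nm T_F^2\le\tr T$. The Gram matrix $\Gamma=T^\top T+(I-T)^\top(I-T)$ satisfies $\Gamma\succeq I/2$. Therefore
\[
\mass_B(d,d)=\tr(T\Gamma^{-1}T^\top)\le2\tr T\,.
\]
By Jacobi's formula, $\tr T$ is the derivative of $\tau\mapsto\log J_B(1,e^\tau d)$ at $\tau=0$. By Fact~\ref{fact:det}, this function is convex and nondecreasing. Its derivative at $0$ is therefore at most its increase from $0$ to $\log3$.
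\end{proof}

On the open orthant with sign pattern $B$, the map $\Psi_\lambda$ is linear, and its Jacobian determinant has magnitude $J_B(1,\lambda)$. Vectors with a zero entry, and orthants with $J_B(1,\lambda)=0$, are mapped into a null set. So almost surely no preimage of $q$ is of either kind.

The key step compares $\Psi_\lambda$ with a nearby injective map which has a larger Jacobian.

\begin{lem}[change of variables]\label{lem:cov}
Let $\lambda\in[0,1)$, let $\psi:\R\to(0,\infty)$ be continuous and even, and let $F(z)=\int_0^z\psi$, both applied pointwise. For $\Delta,Y>0$, consider the event that $\nm{q-\bar q}\le2\sqrt n$ and that some $z$ with $\Psi_\lambda(z)=q$ satisfies
\[
\nm{F(z)}\le\Delta\qquad\text{and}\qquad J_{B(z)}\big(1+\psi(z),\ \lambda+\psi(z)\big)\ge Y\,J_{B(z)}(1,\lambda)\,.
\]
This event has probability at most $\exp(3\Delta\sqrt n+\Delta^2)/Y$.
\end{lem}
\begin{proof}
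Define $\widetilde\Psi(z)=\Psi_\lambda(z)+(E_x-E_s)F(z)$. Then $\widetilde\Psi(z)=E_xx(z)+E_ss(z)$, where each $x_i$ is strictly increasing in $z_i$ and each $s_i$ is strictly decreasing in $z_i$. Since $E$ is monotone, $\widetilde\Psi$ is injective. Its Jacobian determinant has magnitude $\widetilde J(z)=J_{B(z)}(1+\psi(z),\lambda+\psi(z))$.

Let $\mathcal S$ be the set of vectors $z$ without zero entries which satisfy the two displayed conditions and $\nm{\Psi_\lambda(z)-\bar q}\le2\sqrt n$. On $\mathcal S$ we have $\nm{\widetilde\Psi(z)-\Psi_\lambda(z)}\le\sqrt2\,\Delta$, because $\nm E\le1$. Hence the density $f$ of $q$ satisfies
\[
f(\Psi_\lambda(z))\le e^{3\Delta\sqrt n+\Delta^2}f(\widetilde\Psi(z))\qquad\text{for }z\in\mathcal S\,.
\]
Changing variables on each orthant, we find that the probability of the event is at most
\[
\int_{\mathcal S}f(\Psi_\lambda(z))\,J_{B(z)}(1,\lambda)\,dz\le\frac{e^{3\Delta\sqrt n+\Delta^2}}Y\int_{\R^n}f(\widetilde\Psi(z))\,\widetilde J(z)\,dz\,.
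\]
The last integral is at most $1$, since $\widetilde\Psi$ is injective.
\end{proof}

\begin{lem}[smoothed degeneracy]\label{lem:smooth}
Let $R\ge1$ and $t>0$, and suppose that $\lambda_0=t^3/R^2<1$. Fix $\lambda\in\{0,\lambda_0\}$. With probability $1-O(1/n)$, every $z$ with $\Psi_\lambda(z)=q$ and $\nm z\le R\sqrt n$ satisfies
\[
\min_i|z_i|\ge n^{-2}\qquad\text{and}\qquad\deg(z)=O(nt+\log n)\,.
\]
\end{lem}
\begin{proof}
We have $\nm{q-\bar q}\le2\sqrt n$ except with probability $e^{-n/2}$. Write $B=B(z)$. Since $\lambda+\psi\ge\lambda(1+\psi)$, Fact~\ref{fact:det} gives the two lower bounds
\begin{equation}\label{eq:twobounds}
J_B(1+\psi,\lambda+\psi)\ge J_B(1,\lambda)\prod_i\big(1+\psi(z_i)\big)\,,\qquad J_B(1+\psi,\lambda+\psi)\ge J_B(1,\psi)\,.
\end{equation}

First take $\psi(z)=n/(1+n^2|z|)^2$, for which $\nm{F(z)}\le n^{-1/2}$. If some $|z_i|<n^{-2}$, then the product in \eqref{eq:twobounds} is at least $n/4$. By Lemma~\ref{lem:cov}, this has probability $O(1/n)$.

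The bound on $\deg(z)$ is trivial for $t\ge1$. For $t<1$, take $\psi=3\varphi$. Then $|F(z_i)|\le3\lambda_0|z_i|+3t$. Since $\lambda_0R\le t$, we get $\nm{F(z)}\le6t\sqrt n$. Apply Lemma~\ref{lem:cov} with $\Delta=6t\sqrt n$ and $Y=ne^{54nt}$. Except with probability $1/n$,
\[
J_B(1+\psi,\lambda+\psi)<Y\,J_B(1,\lambda)\,.
\]
Each index with $|z_i|\le t$ has $\psi(z_i)\ge3/4$. By the first bound in \eqref{eq:twobounds}, there are $O(\log Y)$ such indices. By the second bound, and because $\varphi\ge\lambda$,
\[
J_B(1,3\varphi)<Y\,J_B(1,\lambda)\le Y\,J_B(1,\varphi)\,.
\]
Lemma~\ref{lem:massdet} now gives $\mass_B(\varphi,\varphi)\le2\log Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:main} with $t=R^{4/7}n^{-1/7}$ and $\lambda_0=t^3/R^2=R^{-2/7}n^{-3/7}$. Suppose that a solution with $\nm{z^*}\le R\sqrt n$ exists. Then $\nm{z^0}\le R\sqrt n$ by Lemma~\ref{lem:reg}, so Lemma~\ref{lem:smooth} applies to both $z^*$ and $z^0$. Outside an event of probability $O(1/n)$, the hypotheses of Theorem~\ref{thm:instance} hold with $\varepsilon=n^{-2}$ and
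\[
k=O\big(nt+\log n+\lambda_0R^2n/t^2\big)=O(nt+\log n)\,.
\]
The number of solves is $\Ot(1/\lambda_0+\sqrt{nt})=\Ot(n^{3/7}R^{2/7})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lp}]
Let $L=\{(x,s):Ax=0,\ Hx-s\in\operatorname{range}(A^\top)\}$. This subspace has dimension $n$, and on it $\ip xs=x^\top Hx\ge0$. Let $E$ have orthonormal rows and kernel $L$, and fix $x_0$ with $Ax_0=b$. The optimality conditions say that $(x-\ell,s)$ solves \texttt{LCP}$(E,q)$ for $q=E(x_0-\ell,\ c+Hx_0)$. This vector is Gaussian with covariance $\sigma^2EE^\top=\sigma^2I$, so Theorem~\ref{thm:main} applies. Every solve in the algorithm depends only on the feasible affine space, so $E$ need not be formed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qo}]
Take $E=[A\ \ {-I}]/\sqrt2$ and $q=b/\sqrt2$. Then $E$ is monotone and $\nm E\le1$. The noise level is $\sigma/\sqrt2$, so we replace $R$ by $\sqrt2R$ and rescale the noise level to $1$.

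Here Stage 0 can be accelerated. The vector $x^0=(z^0)^+-\lambda_0(z^0)^-$ has the same signs as $z^0$, and it is the minimizer of
\[
\Big(\tfrac12x^\top Ax-b^\top x\Big)+\Big(\tfrac{\lambda_0}2\nm{x^+}^2+\tfrac1{2\lambda_0}\nm{x^-}^2\Big)\,.
\]
The first term has a $1$-Lipschitz gradient. The second is separable and $\lambda_0$-strongly convex. The accelerated composite gradient method \cite{Nes13} reduces the objective error by a factor $\rho$ in $O(\lambda_0^{-1/2}\log(\rho/\lambda_0))$ iterations, each using $O(1)$ products with $A$. The error at $x=0$ is at most $R^2n/\lambda_0$, and by Lemma~\ref{lem:smooth} all entries of $x^0$ have magnitude at least $\lambda_0n^{-2}$. So the signs are found after $\Ot(\lambda_0^{-1/2})$ iterations, and we test them as before.

With $t=R^{1/2}n^{-1/4}$ and $\lambda_0=t^3/R^2$, the total is $\Ot(\lambda_0^{-1/2}+\sqrt{nt})=\Ot(n^{3/8}R^{1/4})$.
\end{proof}

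\begin{proof}[Proof of Corollary~\ref{cor:box}]
With probability $1-O(1/n)$, all noise entries have magnitude at most $1/2$. The box is then nonempty, so a solution exists. The problem is equivalent to finding $(x,y)\ge0$ complementary to $(s,s')\ge0$, where $s=Mx+y+c$ and $s'=u-x$. This is an instance of \texttt{LCP} of dimension $2n$. After dividing the equations by $3$, it has $\nm E\le1$ and noise level $\sigma/3$. Since $u>0$, the vectors $s$ and $y$ have disjoint supports, and $s-y=Mx+c$. Hence every solution has norm $O(\sqrt n)$, and Theorem~\ref{thm:main} applies with $R=O(1/\sigma)$.
\end{proof}

\section{Discussion and Outlook}

We have shown that no structure in the matrix is needed to go below $\sqrt n$ solves, provided that the linear data are noisy. Several questions remain.
\begin{itemize}
\item \textbf{The exponent.} The value $3/7$ balances $1/\lambda_0$ against $\sqrt{n\lambda_0^{1/3}}$. A method for Stage 0 with cost $\lambda_0^{-1/3}$ would give $n^{1/3}$, the exponent asked about in \cite{Vla25}. We have no matching lower bound.
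\item \textbf{The size of the solution.} We use an $\ell_2$ bound on both the primal and the dual solution. Does a bound on the primal solution alone suffice?
\item \textbf{Approximate solvers.} Our analysis assumes exact solves. A version which tolerates errors would turn our bounds into work and depth bounds for smoothed flow problems, where the systems are Laplacian.
\item \textbf{Structure instead of noise.} Theorem~\ref{thm:instance} holds for every instance which meets its nondegeneracy conditions. Are there natural classes of programs for which $k$ is small in the worst case?
\end{itemize}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:jac}]
Dots denote derivatives in the direction $m=(u,y)$. We have $\dot\Theta=U+Y$, where $U=(-2u,-2\chi u)$ and $Y=(\beta y,0)$. Also $\dot\chi=-2\chi(1-\chi)u$. Writing $\mathcal C\dot\Theta=(\dot\pi,\dot\pi')$, we get
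\[
\dot g=\dot\pi\,,\qquad\dot\omega=\dot\pi+\chi\dot\pi'-2\chi(1-\chi)\pi'u\,,\qquad Km=\Big(u-\frac{\dot\omega}\omega\,,\ y-\frac{\dot g}g\Big)\,.
\]

\emph{Part 1.} The cross terms between $u$ and $y$ cancel:
\begin{align*}
-2\ip u{\dot\omega}-\beta\ip y{\dot g}&=\ip{U-Y}{\mathcal C(U+Y)}+4\ip{\chi(1-\chi)\pi'}{u^2}\\
&\ge-\ip Y{\mathcal CY}\ge-\beta^2\ip g{y^2}\,.
\end{align*}
The last step uses the bound on the upper left block of $\mathcal C$. Therefore
\[
\ip m{Km}_{\omega,g}\ge2\ip\omega{u^2}+\beta(1-\beta)\ip g{y^2}\ge\alpha\nm m_{\omega,g}^2\,.
\]
Next, $0\preceq\mathcal C\preceq2\diag\Pi$ implies
\[
\sum_i\frac{\dot\pi_i^2}{\pi_i}+\sum_i\frac{(\dot\pi'_i)^2}{\pi'_i}\le4\ip\Pi{\dot\Theta^2}=O\big(\nm m_{\omega,g}^2\big)\,,
\]
where terms with a zero denominator have a zero numerator and are omitted. Since $\omega\ge\pi+\chi\pi'$ and $\chi\le1$, it follows that $\nm{Km}_{\omega,g}=O(\nm m_{\omega,g})$. Using $p=C/\alpha$, we conclude that
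\[
\nm{(K-pI)m}_{\omega,g}^2\le\big(p^2-2p\alpha+O(1)\big)\nm m_{\omega,g}^2\le(p^2-p\alpha)\nm m_{\omega,g}^2\le(1-2\kappa)^2p^2\nm m_{\omega,g}^2\,.
\]

\emph{Part 2.} By Lemma~\ref{lem:lev}(2), $|\dot\pi|=O(\pi\nm m_\infty)$ and $|\dot\pi'|=O(\pi'\nm m_\infty)$. This gives the first claim. For the second, write
\[
\dot g_i=\beta\pi_iy_i-\beta\sum_{j\le n}P_{ij}^2y_j+(\mathcal CU)_i\,.
\]
The last term has magnitude at most $4\pi_i\nm u_\infty$. Since $\sum_jP_{ij}^2=\pi_i$ and $P_{ij}^2\le\pi_i\pi_j$ for $j\le n$, Cauchy--Schwarz gives
\[
\Big|\sum_{j\le n}P_{ij}^2y_j\Big|\le\pi_i^{1/2}\Big(\sum_{j\le n}P_{ij}^2y_j^2\Big)^{1/2}\le\pi_i\ip g{y^2}^{1/2}\,.
\]
Hence $(Km)_{n+i}-py_i$ equals $-(p-1+\beta\pi_i/g_i)\,y_i$, up to an error of $\ip g{y^2}^{1/2}+4\nm u_\infty$. The coefficient $p-1+\beta\pi_i/g_i$ lies between $0$ and $p-\alpha=(1-4\kappa)p$.

\emph{Part 3.} The block equals $I-\beta\diag(g)^{-1}\mathcal C_{11}$, where $\mathcal C_{11}$ is the upper left block of $\mathcal C$. The claim follows from $0\preceq\mathcal C_{11}\preceq\diag g$.
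\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:track}]
Let $f=\sinh(\Lambda\bar e)$, and let $\nm f_*$ be its dual norm, so that $\ip f\delta=-h\nm f_*$. Note that $\mix{e^+-e}\le2h$. By the mean value theorem,
\[
\Phi(e^+)-\Phi(e)=\Lambda\ip{\sinh(\Lambda\widetilde e)}{e^+-e}
\]
for some $\widetilde e$ with $\nm{\widetilde e-\bar e}_\infty\le3h$. Pointwise,
\[
|\sinh(\Lambda\widetilde e)-f|\le(e^{3\Lambda h}-1)\cosh(\Lambda\bar e)\le\tfrac\kappa4(|f|+1)\,.
\]
Therefore
\[
\frac{\Phi(e^+)-\Phi(e)}\Lambda\le-h\nm f_*+(1-\kappa)h\nm f_*+\frac\kappa4\cdot2h\big(\nm f_*+2n\big)=-\frac{\kappa h}2\big(\nm f_*-2n\big)\,.
\]
If $\nm f_*\ge2n$, then $\Phi$ does not increase. Otherwise $\nm f_\infty\le n\nm f_*<2n^2$, and
\[
\Phi(e^+)\le2n\,e^{3\Lambda h}(2n^2+1)\le16n^3\,.\qedhere
\]
\end{proof}

\begin{thebibliography}{BBHK25}\small
\bibitem[AM15]{AM15} A. El Alaoui and M. W. Mahoney. Fast randomized kernel ridge regression with statistical guarantees. In \emph{NIPS}, 2015.
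\bibitem[BBHK25]{BBHK25} E. Bach, A. E. Black, S. Huiberts and S. Kafer. Beyond smoothed analysis: analyzing the simplex method by-the-book. arXiv:2510.21613, 2025.
\bibitem[BCLL18]{BCLL18} S. Bubeck, M. B. Cohen, Y. T. Lee and Y. Li. An homotopy method for $\ell_p$ regression provably beyond self-concordance and in input-sparsity time. In \emph{STOC}, 2018.
\bibitem[BLSS20]{BLSS20} J. van den Brand, Y. T. Lee, A. Sidford and Z. Song. Solving tall dense linear programs in nearly linear time. In \emph{STOC}, 2020.
\bibitem[CLS21]{CLS21} M. B. Cohen, Y. T. Lee and Z. Song. Solving linear programs in the current matrix multiplication time. \emph{J. ACM}, 68(1), 2021.
\bibitem[DST11]{DST11} J. Dunagan, D. A. Spielman and S.-H. Teng. Smoothed analysis of condition numbers and complexity implications for linear programming. \emph{Math. Program.}, 126:315--350, 2011.
\bibitem[KMY89]{KMY89} M. Kojima, S. Mizuno and A. Yoshise. A polynomial-time algorithm for a class of linear complementarity problems. \emph{Math. Program.}, 44:1--26, 1989.
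\bibitem[LM79]{LM79} P.-L. Lions and B. Mercier. Splitting algorithms for the sum of two nonlinear operators. \emph{SIAM J. Numer. Anal.}, 16(6):964--979, 1979.
\bibitem[LS19]{LS19} Y. T. Lee and A. Sidford. Solving linear programs with $\sqrt{\mathrm{rank}}$ linear system solves. arXiv:1910.08033, 2019.
\bibitem[LST26]{LST26} C.-H. Liu, A. Sidford and T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.
\bibitem[Mad13]{Mad13} A. Madry. Navigating central path with electrical flows: from flows to matchings, and back. In \emph{FOCS}, 2013.
\bibitem[MT14]{MT14} M. Mut and T. Terlaky. A tight iteration-complexity upper bound for the MTY predictor-corrector algorithm via redundant Klee--Minty cubes. Technical report, Lehigh University, 2014.
\bibitem[MTY93]{MTY93} S. Mizuno, M. J. Todd and Y. Ye. On adaptive-step primal-dual interior-point algorithms for linear programming. \emph{Math. Oper. Res.}, 18(4):964--981, 1993.
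\bibitem[Nes13]{Nes13} Yu. Nesterov. Gradient methods for minimizing composite functions. \emph{Math. Program.}, 140:125--161, 2013.
\bibitem[NN94]{NN94} Yu. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem[Ren88]{Ren88} J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. \emph{Math. Program.}, 40:59--93, 1988.
\bibitem[Rot26]{Rot26} E. Rothberg. Hybridizing PDHG and interior-point methods. arXiv:2603.03150, 2026.
\bibitem[SS11]{SS11} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 40(6):1913--1926, 2011.
\bibitem[ST03]{ST03} D. A. Spielman and S.-H. Teng. Smoothed analysis of interior-point algorithms: termination. arXiv:cs/0301019, 2003.
\bibitem[TY96]{TY96} M. J. Todd and Y. Ye. A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. \emph{Ann. Oper. Res.}, 62:233--252, 1996.
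\bibitem[Vai96]{Vai96} P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.}, 73:291--341, 1996.
\bibitem[Vla25]{Vla25} A. Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices. In \emph{STOC}, 2025.
\bibitem[Ye92]{Ye92} Y. Ye. On the finite convergence of interior-point algorithms for linear programming. \emph{Math. Program.}, 57:325--335, 1992.
\end{thebibliography}

\end{document}
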